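\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Inhomogeneous turbulence for the cubic NLS]{Inhomogeneous turbulence for the cubic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the space-inhomogeneous wave kinetic equation from the cubic nonlinear Schr\"odinger equation on $\R^d$, $d\ge12$, with slowly modulated Gaussian data. The equation carries no noise, renormalization or cutoff, and the derivation holds on every time interval on which the kinetic equation has a Schwartz solution. The field remains locally Gaussian, and its Wigner transform converges in mean square.
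\end{abstract}
\maketitle

\section{Introduction}

Wave turbulence theory predicts that a weakly nonlinear random wave field behaves on large scales like a gas of wavepackets, which travel at their group velocities and exchange energy in resonant collisions. For the cubic Schr\"odinger equation, the collisional half of this picture is a theorem of Deng and Hani \cite{DH1,DH2,DH3}. Their fields are statistically translation invariant, so no transport is visible. Hani, Shatah and Zhu \cite{HSZ} obtained transport and collisions together for the Wick NLS, a model from which all self-interactions are removed, and named the corresponding result for the true equation as the next goal.

We prove that result in dimensions $d\ge12$, on the whole smooth lifespan of the kinetic solution.

\subsection{Equation and ensemble}
We consider
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu+\tfrac12\Delta u=\lambda|u|^2u,\qquad x\in\R^d,
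\end{equation}
as $\lambda\downarrow0$, and denote the kinetic time by $T=\lambda^{-2}$. We write $D=-i\nabla$, $\bar dk=(2\pi)^{-d}dk$, and $\Op$ for the Weyl quantization.

The datum $u_{\rm in}$ is \emph{well prepared with profile} $W_{\rm in}$ if it is a centered, circularly symmetric Gaussian field with covariance operator $\Op(W^\lambda_{\rm in}(x/T,k))$, where $W^\lambda_{\rm in}=W_{\rm in}+O(\lambda^2)$ in $\mathscr S(\R^{2d})$. The main example is the wavepacket ensemble of \cite{HSZ},
\[
u_{\rm in}(x)=(2\pi L)^{-d/2}\sum_{k\in L^{-1}\mathbb Z^d}\phi(x/T,k)e^{ik\cdot x}\mathfrak g_k,\qquad T=L^\alpha,\quad 0<\alpha<1,
\]
with $\phi\in\mathscr S$ and independent standard complex Gaussians $\mathfrak g_k$. By Poisson summation it is well prepared with profile $|\phi|^2$. So is its Wiener integral version $L=\infty$.

\subsection{Effective dynamics}
Put $k_1=k-q$, $k_3=k-p$ and $k_2=k-p-q$, so that $|k|^2-|k_1|^2+|k_2|^2-|k_3|^2=2p\cdot q$. With $W_i=W(\theta,x,k_i)$, the wave kinetic equation reads
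\begin{equation}\tag{WK}\label{WK}
(\partial_\theta+k\cdot\nabla_x)W=4\pi\iint\delta(p\cdot q)\,(W_1W_2W_3-WW_2W_3+WW_1W_3-WW_1W_2)\,\bar dp\,\bar dq .
\end{equation}
It is locally well posed in $\mathscr S$ by \eqref{tame} below. A solution defines the covariance
\[
F_\theta(x,x')=\int e^{ik\cdot(x-x')}\,W\Bigl(\theta,\frac{x+x'}{2T},k\Bigr)\bar dk .
\]

\begin{theorem}\label{main}
Let $d\ge12$ and $0<\theta_*<\infty$. Let $W\in C([0,\theta_*];\mathscr S(\R^{2d}))$ solve \eqref{WK}, and let $u_{\rm in}$ be well prepared with profile $W(0)$. Fix $b\ge1$ and an integer $s_0>d/2$. For small $\lambda$ there is an event $\mathcal E$, of probability at least $1-T^{-b}$, on which \eqref{NLS} has a solution $u\in C([0,\theta_*T];H^{s_0})$ with datum $u_{\rm in}$. For every $J\ge1$, uniformly in $\theta\in[0,\theta_*]$ and $x_i,x_i'\in\R^d$,
\begin{equation}\label{moments}
\E\Bigl[\one_{\mathcal E}\prod_{i=1}^Ju(\theta T,x_i)\overline{u(\theta T,x_i')}\Bigr]
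=\sum_{\sigma\in\mathfrak S_J}\prod_{i=1}^JF_\theta(x_i,x'_{\sigma(i)})+O(\lambda^{1/50}).
\end{equation}
Consequently, if $\mathcal W[u](x,k)=\int e^{-ik\cdot y}u(x+\frac y2)\overline{u(x-\frac y2)}\,dy$ and $f\in\mathscr S(\R^{2d})$, then
\begin{equation}\label{wigner}
\sup_{\theta\le\theta_*}\E\Bigl[\one_{\mathcal E}\Bigl|\iint f(x,k)\bigl(\mathcal W[u(\theta T)](Tx,k)-W(\theta,x,k)\bigr)dx\,dk\Bigr|^2\Bigr]\lesssim\lambda^{1/50}.
\end{equation}
\end{theorem}

Neither $W$ nor $\theta_*$ is assumed small. The restriction $d\ge12$ comes from our counting and decay estimates. The dimensions $3\le d\le11$ remain open.

\subsection{Earlier work}
In the homogeneous setting, Lukkarinen and Spohn \cite{LS} treated equilibrium correlations on a lattice. Deng and Hani derived the kinetic equation on large tori for $d\ge3$, first for short kinetic times \cite{DH1,DH2} and then on its full lifespan \cite{DH3}. The last paper records the inhomogeneous problem without noise as unresolved.

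In the inhomogeneous setting, Ampatzoglou, Collot and Germain \cite{ACG} treated quadratic equations up to times shorter than the kinetic time by a small power. Hannani, Rosenzweig, Staffilani and Tran \cite{HRST} reached the kinetic time for a KdV-type equation with noise. The limit in \cite{HSZ} contains only the term $W_1W_2W_3$ of \eqref{WK} and is taken after a truncation of the chaos expansion.

\subsection{Method}
The mean field $2\lambda\E|u|^2$ now depends on position. It cannot be gauged away, and it produces phases of size $\lambda T=\lambda^{-1}$. The same factor amplifies every error in the density at low frequencies. The proof has four ingredients.
\begin{enumerate}
\item The nonlinearity is switched on through a complex parameter $\zeta$, chosen so that the kinetic solution is analytic on a disk of radius larger than one. A single power series then covers $[0,\theta_*]$.
\item Diagrams are expanded around the kinetic solution and its first correction, with the mean field inside the propagators.
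\item They are estimated by counting wavepackets of width $\lambda^{-1}$, which the mean field essentially preserves.
\item Vertices with a small momentum transfer are regarded as potentials, and the factor $\lambda^{-1}$ is recovered from commutators.
\end{enumerate}

Several ideas are borrowed. Classifying vertices by their number of free momenta goes back to \cite{LS}. The rigidity principle, the special role of ladders, the unit cube decomposition, the use of a parametrix and the cancellations at small momentum transfer have homogeneous precedents in \cite{DH1,DH2}; see also \cite{BC}. Expanding around the evolving two-point function is close in spirit to \cite{LM,DH3}. We use the notation of \cite{MSR} for diagrams and Sj\"ostrand's algebra in the form of \cite{Gr}. The third order collision term appears formally in \cite{RS}, and resummation by conformal maps is classical.

\subsection*{Conventions}
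Times lie in $[0,\theta_*T]$, and all graphs have $O(\log T)$ vertices. We fix
\[
r=\lambda^{2/5}.
\]
The letter $\Lambda$ denotes a factor $C_\varepsilon T^\varepsilon$, with $\varepsilon>0$ arbitrarily small, which may change from line to line. \emph{Negligible} means $O(T^{-\infty})$. We fix an even real cutoff $\chi$ of Gevrey class $2$, equal to $1$ on the unit ball and supported in its double. We put $P_K=\chi(D/K)$ and $P=P_M$, where $M=T^{o(1)}$ is chosen in \S\ref{sec:dyn}.

\subsection*{Organization of the paper}
Sections \ref{sec:graphs} and \ref{sec:count} contain the combinatorial and counting estimates. In \S\ref{sec:diag} we set up the expansion and state its main estimate, Proposition \ref{prop:main}. Its analytic ingredients are in \S\ref{sec:osc} and its proof is in \S\ref{sec:est}. We deduce Theorem \ref{main} in \S\ref{sec:dyn}.

\section{Graphs and eliminations}\label{sec:graphs}

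\subsection{Definitions}
A \emph{graph} $H$ is a connected directed multigraph, loops allowed, with two incoming and two outgoing half-edges at each of its $n$ vertices. One edge is the \emph{root}, and $H^\circ$ is $H$ without it.

A nonempty set $S$ of vertices is a \emph{two-point set} if exactly two of its half-edges do not belong to edges of $H^\circ$ inside $S$. The whole vertex set is an example. Joining these two half-edges gives a graph $H_S$, and replacing $S$ by an edge gives $H/S$. All edge cuts have even size, so $H_S$ is $4$-edge-connected when $S$ is minimal. A minimal $S$ with at most three vertices is a \emph{loop}, a \emph{sunset} (a triple edge), or a \emph{triangle} (double edges $v_1v_2$ and $v_2v_3$, and a single edge $v_1v_3$).

A \emph{rung} is a double edge of $H^\circ$ whose endpoints lie on no other multiple edge or loop. Two rungs are \emph{adjacent} if two disjoint edges, called \emph{rails}, join them. A rung is adjacent to at most two others. Let $\varpi$ be the number of triple edges of $H^\circ$ plus the number of chains of three successively adjacent rungs.

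A \emph{block} is a $2$-edge-connected component with at least one edge. An \emph{elimination} starts from $H^\circ$ and repeats the following step until no block remains: choose a block and a vertex of degree $2$ or $3$ in it, and delete that vertex. Such a vertex exists because the block is a proper subgraph of $H$.

The deletion leaves the block connected and lowers the cycle rank by $1$ or $2$. This number is the \emph{type} of the vertex, and vertices that are never chosen have type $0$. Let $Z$ be the number of vertices of type $1$. Since $H^\circ$ has cycle rank $n$, types $0$ and $2$ each occur $(n-Z)/2$ times.

\subsection{Rigidity}
\begin{lemma}\label{lem:rigid}
\emph{(a)} There is an elimination with $n\le43(Z+\varpi)$. It has $Z\ge1$ if $H^\circ$ has no triple edge.

\emph{(b)} If $H$ is $4$-edge-connected, $n\ge4$, and $H$ is not the complete graph $K_5$, then $Z\ge2$ for some choice of root and elimination.
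\end{lemma}

\begin{proof}
(a) Call a vertex of degree $3$ in a block \emph{paired} if it has a multiple edge to another such vertex. Choose a vertex of degree $2$ when possible, otherwise an unpaired vertex of degree $3$, otherwise a paired one. A type $2$ step is \emph{quiet} if it turns its block into exactly one block, and that block has minimum degree at least $3$.

Suppose that a type $2$ step at $v$ leaves a tree. Every leaf of the tree has at least two edges to $v$. Hence the tree is a point and the block was a triple edge. So at most $Z+\varpi$ steps leave no block, and $Z\ge1$ in the absence of triple edges. The successive blocks form a forest, so at most $Z+\varpi$ steps leave several blocks. At most $Z$ steps leave one block having a vertex of degree $2$. The number $E$ of type $2$ steps that are not quiet is therefore at most $2Z+2\varpi$.

Consider a quiet step at $v$. If $v$ is unpaired, its deletion creates no leaf, and it lowers three distinct vertices from degree $4$ to degree $3$. If $v$ is paired with $w$, then deleting both creates no leaf, since the third edge of such a leaf would have been a bridge. So the step lowers two distinct vertices $v',w'$ from degree $4$ to degree $3$. In this case all vertices of degree $3$ were paired. The next step can thus be paired only if $v'$ is paired with $w'$, and then we choose $v'$. Three successive quiet paired steps therefore give a chain of three rungs.

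Let $A$ and $B$ count the quiet unpaired and quiet paired steps. We have shown
\[
3A+2B\le n=Z+2(A+B+E),\qquad B\le2(A+E)+\varpi .
\]
Thus $A\le Z+2E$, and $n\le Z+6(A+E)+2\varpi\le43Z+38\varpi$.

(b) There are no loops or triple edges, so every block eventually yields a type $1$ step. If $vw$ is a double edge, take as root another edge at $v$. Only four edges leave $\{v,w\}$, so $H-v-w$ is connected. Deleting $v$ and then $w$ gives a type $1$ step and leaves cycle rank $n-3>0$. Hence $Z\ge2$.

If $H$ is simple, proceed as in (a). Suppose that exactly the first $j$ steps are quiet, so that $3j\le n-2$. The next step either leaves two blocks, or is followed by a type $1$ step which leaves cycle rank $n-2j-3$. Hence $Z\ge2$ unless $n=2j+3\ge3j+2$, which forces $H=K_5$.
\end{proof}

A \emph{flow} is a function on the edges that obeys Kirchhoff's law. Let $\ell_v^+$ (resp.\ $\ell_v^-$) be the difference of its values on the two incoming (resp.\ outgoing) edges at $v$.

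\begin{lemma}\label{lem:indep}
Each of the families $(\ell_v^+)_v$ and $(\ell^-_v)_v$ is linearly independent on flows. If $H$ is $4$-edge-connected, the difference of the values on two distinct edges is a nonzero form.
\end{lemma}

\begin{proof}
A form vanishes on all flows exactly when its coefficient on each edge is $\psi(\text{head})-\psi(\text{tail})$ for some function $\psi$. For $\sum c_v\ell_v^+$, this makes $\psi(v)$ the mean of $\psi$ over the two predecessors of $v$. As $H$ is strongly connected, $\psi$ is constant and $c=0$. The case of $\ell^-$ is symmetric. In the last assertion, a level set of $\psi$ would give a cut with two edges.
\end{proof}

\section{Phase space counting estimates}\label{sec:count}

A \emph{label} $\gamma=(y,\kappa)\in\R^{2d}$ represents a wavepacket with \emph{momentum} $\lambda\kappa$, located at $\lambda^{-1}\gamma(\theta)$ at time $\theta T$, where $\gamma(\theta)=y+\theta\kappa$.

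Consider a vertex with incoming labels $\gamma_1,\gamma_3$ and outgoing labels $\gamma_2,\gamma_4$, subject to $\gamma_1+\gamma_3=\gamma_2+\gamma_4$. Let $\alpha=\gamma_1-\gamma_2$ and $\beta=\gamma_3-\gamma_2$, with momenta $p$ and $q$. For $\omega\in\R$ define
\begin{equation}\label{weight}
w_\omega=\lambda^{d-1}\one_{r/2\le|p|,|q|\le\Lambda}\,\one_{|p\cdot q-\omega|\le\Lambda\lambda}\int_{-1}^{\theta_*+1}\one_{|\alpha(\theta)|+|\beta(\theta)|\le\Lambda}\,d\theta .
\end{equation}
Label the half-edges of $H$ so that Kirchhoff's law holds and the two labels on each edge differ by a prescribed \emph{shift}. Fix one label, and integrate $\prod_vw_{\omega_v}$ over the remaining $n$ free labels. Let $\mathcal F(H)$ be the supremum of the result over all shifts and all $\omega_v$.

The weights are invariant under a common translation of the labels, and changes of spanning tree are unimodular. So $\mathcal F(H)$ does not depend on the root. Integrating first inside a two-point set gives
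\begin{equation}\label{factor}
\mathcal F(H)\le\mathcal F(H_S)\,\mathcal F(H/S),
\end{equation}
where $\mathcal F=1$ for a graph without vertices.

\begin{proposition}\label{prop:count}
\emph{(a)} For every elimination, $\mathcal F(H)\le\Lambda^n\lambda^{Z/5}$. If the two incoming momenta are required to differ by at most $\Lambda\lambda^{1/2}$ at $f$ given vertices, one gains a further $\lambda^{2f}$.

\emph{(b)} If $H$ is $4$-edge-connected and $n\ge4$, then $\mathcal F(H)\le\Lambda^n\lambda^{5/3}$.

\emph{(c)} We have $\mathcal F(H_S)\le\Lambda$ for a sunset and $\mathcal F(H_S)\le\Lambda\lambda$ for a triangle. Both bounds gain $\lambda^{1/2}$ if the integrals in \eqref{weight} are restricted to an interval of length $O(\lambda^{1/2})$.
\end{proposition}

\begin{proof}
\emph{Step 1: One vertex.} Fix the root label and choose the others in the order of elimination. At each step the unknown labels are those in blocks, because the label of a bridge is determined by conservation. A vertex of type $m$ thus carries $m$ free labels. For type $2$ we take the two edges oriented oppositely to the known one, which amounts to taking $\alpha,\beta$.

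A label $\xi$ of momentum $\ell$ satisfies $|\xi(\theta)|\le\Lambda$ on a set of $\theta$ of measure at most $\Lambda\lambda/|\ell|$. Integrating $w_\omega$ over $\theta$ and the free positions therefore gives, up to $\Lambda$, the following factors and measures, where $\one_\omega=\one_{|p\cdot q-\omega|\le\Lambda\lambda}\one_{|p|,|q|\le\Lambda}$:
\[
\begin{array}{l|l|l}
\text{type }2&\lambda^{-d}&\lambda^{-1}\one_\omega\,dp\,dq\\
\text{type }1,\ \alpha\text{ known (or symmetrically }\beta)&\lambda|p|^{-2}&\lambda^{-1}|p|\,\one_\omega\,dq\\
\text{type }1,\ \alpha\mp\beta\text{ known}&\lambda|p\mp q|^{-1}&\lambda^{-1}\one_\omega\,dq\\
\text{type }0&\lambda^d|p-q|^{-1}&
\end{array}
\]
The powers $\lambda^{\pm d}$ cancel. The measures live on slabs or spherical shells. After division by $\Lambda$, each free momentum has, given the earlier variables, a law of mass at most one which gives mass at most $\Lambda\delta^{d-2}$ to every ball of radius $\delta$. For shells, this holds because their planar sections have area at most $\Lambda\lambda$. Let $\mu$ be the resulting measure and $z_1,\dots,z_n$ the free momenta in their order.

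\emph{Step 2: Singular factors.} Let $\ell_1,\dots,\ell_m$ be affine forms in the $z_j$ whose linear parts are independent and have integer coefficients. We claim that
\begin{equation}\label{small}
\mu\{|\ell_i|\le\delta_i\ \forall i\}\le\Lambda^n\prod_i\delta_i^{d-2},\qquad\text{and so}\qquad\int\prod_i|\ell_i|^{-a}d\mu\le\Lambda^n\quad(0\le a<d-2).
\end{equation}
Divide the $i$th row of the coefficient matrix by $\delta_i$, and let $h_j$ be the distance from column $j$ to the span of the later columns. Exactly $m$ of the $h_j$ are nonzero. Their product is the modulus of a nonzero minor, hence at least $\prod\delta_i^{-1}$. If $h_j\ne0$, projecting the constraints orthogonally to the later columns confines $z_j$ to a ball of radius $\sqrt m/h_j$ determined by the earlier variables. This proves the first bound, and dyadic summation gives the second.

\emph{Step 3: Conclusion, except for $K_5$.} Up to signs and shifts, $p\mp q$ is $\ell^\pm_v$, so Lemma \ref{lem:indep} applies. For (a), use $\lambda|p|^{-2}\lesssim\lambda^{1/5}$. Then apply H\"older's inequality with exponents $4,4,2$ to the two families $\ell^\pm$ and the additional constraint, and recall that $d-2\ge10$.

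For (b) with $H\ne K_5$, take $Z\ge2$ from Lemma \ref{lem:rigid} and keep the exact factor at two vertices of type $1$. The forms $p$ which occur are nonconstant by Lemma \ref{lem:indep}. H\"older's inequality with exponents $6,6,3,3$ gives $\Lambda^n\lambda^2$.

Part (c) follows in the same way with $Z=0$ and $Z=1$. The time restriction is used at the vertex of type $2$.

\emph{Step 4: $K_5$.} Let $v_1v_2$ be the root. Eliminate $v_1$, then $v_2$, then a third vertex, so that $Z=1$. Subtract the root label at $v_2$ from all labels. A free edge $v_2v$ then has a label $\gamma$ with $|\gamma(\theta)|\le\Lambda$, where $\theta$ is the time variable at $v_2$.

The weight at $v$ requires $|(\gamma-\xi)(\theta')|\le\Lambda$ for some $\theta'$, where $\xi$ is the label of $v_1v$ plus a shift. Put $X=|\xi(\theta)|$. The momentum of $\gamma-\xi$, which is at most $\Lambda$, then lies in a double cone of aperture $\Lambda/X$. Covering the cone by balls shows that it has mass at most $\Lambda\jb X^{3-d}$.

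The integral over $\theta$ is at most $\Lambda\lambda/|\ell|$, where $\ell$ is the momentum of $\xi$. By \eqref{small}, the required event has $\mu$-measure at most $\Lambda\lambda$. H\"older's inequality with exponents $9,\frac92,\frac32$, for the type $0$ factors, the type $1$ factor and this event, gives $\Lambda\lambda^{1+2/3}$.
\end{proof}

\section{Diagrammatic expansions}\label{sec:diag}

\subsection{Feynman rules}
Consider $2J$ copies of the equation
\begin{equation}\label{zeta}
i\partial_tu_j+\tfrac12\Delta u_j-Vu_j=\lambda c_j(t/T)\bigl(|u_j|^2-2\rho_j\bigr)u_j
\end{equation}
with a common Gaussian datum of covariance $C(0)$. The functions $c_j=c(\zeta_j,\cdot)$ and $\rho_j=\rho(\zeta_j,\cdot)$, constructed below, are analytic in $\zeta_j$ and real for real $\zeta_j$. They satisfy
\[
c(0,\cdot)=0,\qquad c(1,\cdot)=1,\qquad V=2\lambda\rho(1,\cdot).
\]
Thus \eqref{zeta} is \eqref{NLS} at $\zeta_j=1$. We solve it as a formal power series in a real $\zeta_j$. Until \S\ref{sec:dyn} we \emph{truncate} it by placing $P$ in front of the right side and of each $u_j$ there.

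Let $U(t,s)$ be the unitary propagator of the left side and $U(t)=U(t,0)$. By Duhamel's formula and Wick's theorem, the moments
\begin{equation}\label{mom}
\E\prod_{i=1}^JPu_i(t,x_i)\overline{Pu_{J+i}(t,x_i')}
\end{equation}
are given by the Feynman diagrams with line and vertex
\[
G_0(t,s)=\begin{pmatrix}\jb{a\bar a}&\jb{a\bar b}\\ \jb{b\bar a}&\jb{b\bar b}\end{pmatrix}
=\begin{pmatrix}U(t)C(0)U(s)^*&\one_{t>s}U(t,s)\\ \one_{t<s}U(t,s)&0\end{pmatrix},
\]
\[
-i\lambda\sum_j\iint c_j\,(\bar b_ja_j-\bar a_jb_j)(\bar a_ja_j-2\rho_j)\,dx\,dt .
\]
Every leg carries $P$, and the off-diagonal entries connect equal copies only. The $b$-leg of a vertex is its \emph{output}. It leads to a later vertex or to an external point, and these lines form the Duhamel trees. The $a\bar a$ lines pair their leaves.

A \emph{diagram} means the underlying directed graph. Its amplitude is summed over copies and over the \emph{species} $a,b$ of the legs. A diagram with $n$ vertices has a combinatorial coefficient at most $C^n$.

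\subsection{The kinetic system}
For a matrix $\mathbf W=(W_{jl}(k))$, define the \emph{frozen line}
\[
e^{-i\tau|k|^2/2}g^0,\qquad g^0=\chi(k/M)^2\begin{pmatrix}\mathbf W&\one_{\tau>0}\\ \one_{\tau<0}&0\end{pmatrix},\qquad\tau=t-s .
\]
For $\nu=2,3$, let $\lambda^\nu e^{-i\tau|k|^2/2}\sigma_\nu(\tau,k)$ be the total amplitude of sunsets, resp.\ triangles, with frozen lines and constant $c_j$. Write
\[
\int(\sigma_2+\lambda\sigma_3)\,d\tau=\begin{pmatrix}0&-\Gamma^\dagger\\-\Gamma&\Xi\end{pmatrix},\qquad
\Xi-\Gamma\mathbf W-\mathbf W\Gamma^\dagger=Q_2(\mathbf W)+\lambda Q_3(\mathbf W).
\]
The first entry vanishes because it would contain a cycle of outputs. Omitting cutoffs, the sunset contributes
\begin{align*}
\Gamma_j&=c_j^2\int_0^\infty\!\!\iint e^{i\tau p\cdot q}\bigl(4W_{jj}(k_2)-2W_{jj}(k_1)\bigr)W_{jj}(k_3)\,\bar dp\,\bar dq\,d\tau,\\
\Xi_{jl}&=2c_jc_l\int_\R\iint e^{i\tau p\cdot q}\,W_{jl}(k_1)W_{lj}(k_2)W_{jl}(k_3)\,\bar dp\,\bar dq\,d\tau,
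\end{align*}
and $\Gamma^\dagger_j$ is the first integral taken over $\tau<0$. When all $c_j=1$ and all $W_{jl}=W$, each entry of $Q_2$ is the right side of \eqref{WK}.

For Schwartz $\mathbf W$, stationary phase gives $\sigma_2=O(\jb\tau^{-d})$. In a triangle, restrict the momenta to unit cubes. The cubes can be summed because the output momenta are determined by the external momentum and the arguments of $\mathbf W$. Integrate first over the loop of the double edge with the larger time difference $\tau_{\max}$, and then over the momentum it transfers. This gives $O(\jb{\tau_{\max}}^{-d/2})$, as in the proof of Lemma \ref{lem:rung}, which is integrable in both time differences. Derivatives in $k$ are taken by translating all momenta. Hence $\Gamma,\Gamma^\dagger$ have bounded derivatives, and $\Xi,Q_2,Q_3$ are Schwartz, uniformly in $M\le\infty$. In \eqref{sys} and \eqref{corr} we take $M=\infty$.

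\begin{lemma}\label{lem:family}
There are $\varrho>1$ and a function $c(\zeta,\theta)$ as above, analytic near $|\zeta|\le\varrho$ and smooth in $\theta$, such that
\begin{equation}\label{sys}
(\partial_\theta+k\cdot\nabla_x)\mathbf W^0=Q_2(\mathbf W^0),\qquad W^0_{jl}(0)=W(0),
\end{equation}
has a solution in $C([0,\theta_*];\mathscr S)$ which is analytic and bounded for $|\zeta_j|\le\varrho$.
\end{lemma}

\begin{proof}
Let $\|f\|_m$ be the supremum of $\jb k^{d+1}|Yf|$ over products $Y$ of at most $m$ components of $x,k,\partial_x,\partial_k$. Each term of $Q_2$ has the form
\[
f_4(k)\int_0^\infty\!\!\iint e^{\pm i\tau p\cdot q}f_1(k_1)f_2(k_2)f_3(k_3)\,dp\,dq\,d\tau
\]
with one $f_i$ equal to $1$. Its norm $\|\cdot\|_0$ is bounded by the norm $\|\cdot\|_0$ of any prescribed nontrivial factor, times the norms $\|\cdot\|_{m_0}$ of the other two, for some $m_0(d)$.

If the prescribed factor is $f_4$, this is stationary phase. Otherwise fix its argument and integrate over the remaining variable. For $f_2$ the result is $O(\jb\tau^{-d/2})$, and for $f_1,f_3$ it decays rapidly in $\tau(k-k_i)$. When $f_4=1$ it also decays rapidly in $k+k_2$, resp.\ $k-k_i$. These bounds suffice. By Leibniz's rule and $k=k_1-k_2+k_3$, each trilinear term $\mathcal Q$ obeys
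\begin{equation}\label{tame}
\|\mathcal Q(g_1,g_2,g_3)\|_m\lesssim\sum_i\|g_i\|_m\prod_{l\ne i}\|g_l\|_{m/2+m_0}.
\end{equation}
Free transport is bounded in these norms on bounded time intervals. For $m$ large we obtain local well-posedness, persistence of regularity, and stability and analyticity with respect to bounded coefficients $c_j$ that vary in $L^1$.

Suppose first that $c_j=\one_{\theta<z_j}$ with $z_j\in\R$. Then $W^0_{jl}=W$ until time $\min(z_j,z_l)$. Afterwards it solves a linear transport equation whose zeroth order coefficient is computed from $W$. These solutions are bounded uniformly in the $z_j$. Hence \eqref{sys} is solvable on $[0,\theta_*]$ for all complex $c_j$, bounded by $3$, that are sufficiently close in $L^1$ to such step functions.

Let $\psi(z,\theta)=(1+e^{\nu(\theta-z)})^{-1}$ on the rectangle $-2<\operatorname{Re}z<\theta_*+2$, $|\operatorname{Im}z|<1/\nu$. There $|\psi|\le1$, and $\psi$ is within $O(1/\nu)$ of $\one_{\theta<\operatorname{Re}z}$ in $L^1$. Fix $\nu$ large. Let $z(\zeta)$ be a conformal map, real on the real axis, from a disk centered at $0$ onto the rectangle, with $z(0)=-1$ and $z(1)=\theta_*+1$. The disk has radius larger than one. Take $\varrho>1$ below that radius, and
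\[
c(\zeta,\theta)=\frac{\psi(z(\zeta),\theta)-\psi(-1,\theta)}{\psi(\theta_*+1,\theta)-\psi(-1,\theta)}.\qedhere
\]
\end{proof}

\subsection{Renormalized diagrams}
With $\rho^0=\int W\,\bar dk$, let $\mathbf W^1$ solve the linear equation
\begin{equation}\label{corr}
(\partial_\theta+k\cdot\nabla_x)\mathbf W^1=Q_2'(\mathbf W^0)\mathbf W^1+Q_3(\mathbf W^0)+2\nabla\rho^0\cdot\nabla_k\mathbf W^0,\qquad\mathbf W^1(0)=0 .
\end{equation}
Put $W_{jl}=W^0_{jl}+\lambda W^1_{jl}+W_{\rm in}^\lambda-W(0)$. From now on symbols are evaluated at $(t/T,x/T,k)$, and $\Gamma,\Gamma^\dagger,\Xi$ are computed from this $\mathbf W$ with the cutoff $M$.

By a diagonal argument, choose $M_0=T^{o(1)}$ beyond which the tails in $k$ of the Schwartz functions above are negligible. Assume $M\ge2M_0$. With $\Pi_0=P_{M_0}\chi(x/T^2)$, define
\[
C_{jl}(t)=\Pi_0\Op(W_{jl})\Pi_0^*,\qquad\rho_j(t,x)=C_{jj}(t;x,x).
\]
Then $\rho_j$ depends only on $\zeta_j$, it is independent of $M$, and $PC=CP=C$. The datum in \eqref{zeta} is $\Pi_0u_{\rm in}$, whose covariance is $C(0)$.

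Let $\mathcal H=\frac i2\Delta-iV-\lambda^2\Op(\Gamma)$ and $\mathcal H^\dagger=-\frac i2\Delta+iV-\lambda^2\Op(\Gamma^\dagger)$. Define $R(t,s)$ and $R^\dagger(t,s)$ by $\partial_tR=\mathcal HR$ and $\partial_tR^\dagger=R^\dagger\mathcal H^\dagger$, both equal to $1$ at $t=s$. The \emph{pure line} is
\[
G(t,s)=\one_{t>s}\begin{pmatrix}R(t,s)C(s)&R(t,s)\\0&0\end{pmatrix}+\one_{t<s}\begin{pmatrix}C(t)R^\dagger(s,t)&0\\R^\dagger(s,t)&0\end{pmatrix},
\]
with $C(t)$ as its only entry at $t=s$. Define $\tilde\Xi$ by $\partial_tC=\mathcal HC+C\mathcal H^\dagger+\lambda^2\Op(\tilde\Xi)$. The symbolic calculus, with small parameter $1/T$, together with \eqref{sys} and \eqref{corr} gives
\begin{equation}\label{Xi}
\tilde\Xi=\Xi+O(\lambda^2)\quad\text{in }\mathscr S .
\end{equation}
By Duhamel's formula,
\[
G=G_0+G_0\Sigma_{\rm loc}G,\qquad\Sigma_{\rm loc}=\lambda^2\delta(t-s)\Op\begin{pmatrix}0&-\Gamma^\dagger\\-\Gamma&\tilde\Xi\end{pmatrix}.
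\]
Substitute $G_0=\sum_m(-G\Sigma_{\rm loc})^mG$ in each diagram. Loops, sunsets and triangles made of pure lines are pairwise disjoint. Indeed, by submodularity of cuts, a nonempty intersection of two-point sets is a two-point set. They can therefore be grouped independently with the two-leg vertices. Pure loops cancel the vertices containing $\rho_j$ exactly. The pure sunsets $\Sigma_2$ and triangles $\Sigma_3$ combine into the \emph{residual}
\[
X=\Sigma_2+\Sigma_3-\Sigma_{\rm loc}.
\]
So \eqref{mom} is the formal sum of all \emph{renormalized diagrams}: those built from pure lines, quartic vertices and residuals, with no pure loop, sunset or triangle.

At $\zeta=0$ only the $\bar bb$ entry of $X$ survives, and this entry occurs at most once on a line. Hence the coefficients of degree at most $N$ involve only diagrams with $O(N)$ vertices and residuals.

A \emph{source} is a $\bar b_1b_2$ insertion $|P_K\delta_y\rangle\langle P_K\delta_y|$ at a fixed time, with $2K\le M$.

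\begin{proposition}\label{prop:main}
Fix $J$ and $A$. The sum of the renormalized diagrams for \eqref{mom} with at most $A\log T$ vertices and residuals is
\[
\sum_{\sigma\in\mathfrak S_J}\prod_iC_{i,J+\sigma(i)}(t;x_i,x'_{\sigma(i)})+O(\lambda^{1/50}).
\]
The corresponding sum with exactly one source is $O(\lambda^{-2})$. Both bounds are uniform in $|\zeta_j|\le\varrho$ and in all times and positions.
\end{proposition}

\section{Oscillatory estimates and cancellations}\label{sec:osc}

\subsection{Pure lines}
Let $\mathsf S_\tau$ be the class of operators $B$ such that
\[
\|\operatorname{ad}_D^\alpha\operatorname{ad}_x^\beta B\|_{L^2\to L^2}\lesssim_{\alpha,\beta}\lambda^{|\alpha|}(1+\lambda|\tau|)^{|\beta|}.
\]
It is stable under products, adjoints and conjugation by $e^{i\tau\Delta/2}$.

By the theorems of Beals and Calder\'on--Vaillancourt \cite{Zw}, all iterated commutators of an operator with $x$ and $D$ are bounded if and only if all derivatives of its symbol are bounded, with control of seminorms. Apply this after the dilation $x\mapsto\lambda x$. For $|\tau|\lesssim T$, it shows that $\mathsf S_\tau$ is described by the same bounds on $\partial_x^\alpha\partial_k^\beta$ of the left, or right, symbol.

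Note that $1+\lambda|\tau|\lesssim\jb\tau^{1/2}$. At this regularity, an integral over $\R^m$ with a nondegenerate quadratic phase of size $|\tau|\ge1$ is $O(|\tau|^{-m/2})$, uniformly in linear phases. To see this, rescale by $|\tau|^{-1/2}$ and integrate by parts.

\begin{lemma}\label{lem:symbol}
Let $\tau=t-s$. The operators $U(t,s)e^{-i\tau\Delta/2}$ and $G(t,s)e^{-i\tau\Delta/2}$ lie in $\mathsf S_\tau$, and the symbol of the $a\bar a$ entry decays rapidly in $k$. The left symbol of $PG(t,s)Pe^{-i\tau\Delta/2}$ is
\begin{equation}\label{short}
e^{-i\tau V(t,x)}g^0(t/T,x/T,k)+O(\Lambda\jb\tau^2/T)\quad\text{in }\mathsf S_\tau .
\end{equation}
The same holds for $PUP$, with $g^0$ replaced by $\chi(k/M)^2$.
\end{lemma}

\begin{proof}
The operator $B=Re^{-i\tau\Delta/2}$ solves $\partial_tB=\frac i2[\Delta,B]+YB$, where $Y=-iV-\lambda^2\Op(\Gamma)$. This evolution is bounded in operator norm because $V$ is real. Every nontrivial commutator $\operatorname{ad}_D^\alpha\operatorname{ad}_x^\beta Y$ is $O(\lambda^{|\alpha|}/T)$, and commuting $\operatorname{ad}_x$ through $[\Delta,\cdot]$ produces $\operatorname{ad}_D$. Induction on $|\beta|$, and then on $|\alpha|$, gives $B\in\mathsf S_\tau$.

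The function $e^{-i\tau V(s,x)}$ solves the same equation up to $O(\Lambda\jb\tau/T)$ in $\mathsf S_\tau$, after multiplication by $P$. Duhamel's formula and $\partial_tV=O(\lambda/T)$ give \eqref{short} for $R$. The other cases follow by taking adjoints and products with $C$, or by dropping $\Gamma$.
\end{proof}

\subsection{Wavepackets}
Fix $\varphi$ with $\|\varphi\|_2=1$ and $\hat\varphi\in C_c^\infty$. Let $\varphi_\gamma(x)=\lambda^{d/2}e^{i\lambda\kappa\cdot x}\varphi(\lambda x-y)$, so that $\int|\varphi_\gamma\rangle\langle\varphi_\gamma|\,d\gamma=1$ with $d\gamma=dy\,\bar d\kappa$. The norm
\[
\|A\|_{\mathcal A}=\int\sup_\gamma|\langle\varphi_{\gamma+\eta},A\varphi_\gamma\rangle|\,d\eta
\]
is submultiplicative. It is $O(1)$ on $\mathsf S_T$, on translations $\mathsf t_y$, and on multiplication by bounded functions with spectrum in a ball of radius $\lambda$. By Lemma \ref{lem:symbol}, conjugation by $U(t)$ is bounded on $\mathcal A$. Expanding $\delta$ in plane waves shows that $|P\delta_x\rangle\langle P\delta_{x'}|$ has norm at most $\Lambda$.

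Let $[f]$ be the infimum of $\sum\|f_\nu\|_\infty$ over decompositions of $f$ into functions with spectra in balls of radius $\lambda$. Fixing $\eta$ and applying the Cauchy--Schwarz inequality in $\gamma$ gives
\begin{equation}\label{diag}
\sup_y\,\bigl[x\mapsto(PAP)(x,x+y)\bigr]\le\Lambda\|A\|_{\mathcal A}.
\end{equation}

An operator $A$ running from time $s$ to time $t$ is measured by $\|U(t)^*AU(s)\|_{\mathcal A}$. A \emph{mark} is an insertion on a line given by an operator-valued measure in $(t,s)$, and its norm is the total mass. An \emph{elementary line} has the form
\[
U(t)AU(s)^*\,\one_{I}(t)\one_{I'}(s)\one_{I''}(t-s)
\]
with intervals $I,I',I''$. The norm of a line is the infimum of $\int\|A\|_{\mathcal A}$ over its representations as a superposition of elementary lines. Inserting a mark between two lines multiplies the norms.

Pure lines have norm $O(1)$. Indeed, $U(t)^*R(t,s)U(s)=A(t)A(s)^{-1}$, where $A^{\pm1}$ and $U^*CU$ have derivatives $O(1/T)$ in $\mathcal A$. They are thus superpositions of step functions.

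A vertex is \emph{hard} if it carries the multiplier
\[
h=(1-\chi(p/r))(1-\chi(q/r)),\qquad p=k_1-k_2,\quad q=k_3-k_2 .
\]
A hard vertex is a superposition, of bounded mass, of ordinary vertices with translated legs. The translations have size $1/r$, with rapidly decaying tails.

\begin{lemma}\label{lem:graph}
Let $H$ have hard vertices. Let $\mathcal K$ be the operator obtained by opening its root edge at a fixed time and integrating over all vertices. Then $\|\mathcal K\|_{\mathcal A}$ is at most $\Lambda^n\mathcal F(H)$ times the product of the norms of the lines.

Now fix all vertex times, omit the factors $\lambda$, and allow ordinary vertices. Then the same bound holds with $\mathcal F$ replaced by $1$. For a sunset or triangle in which a multiple edge spans a time $\tau$, it holds with $\mathcal F$ replaced by $(1+\lambda|\tau|)^{-d}$.
\end{lemma}

\begin{proof}
Take elementary lines and insert the resolution of the identity on both sides of each $A$. By Lemma \ref{lem:symbol} and the equation for $U$,
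\[
U(t)\varphi_\gamma=\lambda^{d/2}e^{i(k\cdot x-t|k|^2/2)}\psi_\gamma(\lambda t,\lambda x),\qquad k=\lambda\kappa .
\]
For $|k|\le\Lambda$, each derivative of $\psi_\gamma$ is at most $\Lambda$ times a rapidly decaying function of $\lambda x-\gamma(t/T)$.

At a fixed time $\theta T$, a vertex tested on four packets is thus $O(\Lambda\lambda^d)$. Its coefficient is negligible and rapidly decaying unless the packets meet at that time and obey Kirchhoff's law, both up to $\Lambda$. The defect in Kirchhoff's law and the tails are absorbed in a superposition of shifts of total mass $\Lambda$. A vertex of type $m$ now contributes $\Lambda\lambda^{(1-m)d}$ times Lebesgue measure on its free momenta. Two packets that meet, up to given shifts, at two times at distance $\tau$ have relative momentum in a ball of radius $\Lambda/(\lambda|\tau|)$. With Lemma \ref{lem:indep}, this proves the fixed time statements.

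For the first statement, smooth all indicator functions at scale $e^{-\log^3T}$. By the fixed time bound, the error is at most $T^{Cn}e^{-\log^3T}$. The smoothed functions have Fourier transforms with $L^1$ norm $O(\log^3T)$. We may therefore assume that each vertex is integrated against $e^{i\omega t}$ times a smooth cutoff.

Integration by parts in $t$ now localizes $p\cdot q$ to an interval of length $\Lambda\lambda$, and $h$ forces $|p|,|q|\ge r/2$. Since $\lambda\,dt=\lambda^{-1}d\theta$, the coefficient is dominated by a superposition of shifted weights \eqref{weight} of mass $\Lambda$. The matrix of each $A$ is dominated by a superposition of shifts of mass $\|A\|_{\mathcal A}$. Finally, the sum of all shifts is the difference of the two root labels.
\end{proof}

The proof only uses domination by shifts. It therefore allows \emph{joint marks} on two lines, measured in the norm $\mathcal A$ of operators on $L^2(\R^{2d})$. It also preserves restrictions on labels, and restrictions of vertex times to intervals of length $\lambda^{1/2}T$.

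\subsection{Double edges and residuals}
\begin{lemma}\label{lem:rung}
Let two vertices at fixed times $t,s$ be joined by two pure lines, and omit the factor $\lambda^2$. Localize every leg smoothly to a unit frequency cube, and allow the legs to be translated. The result is a joint mark on two lines, of norm
\[
O\bigl(\jb\tau^{-d/2}\bigr)\ \text{ for antiparallel lines},\qquad O\bigl(\jb\tau^{-d/2}(1+\lambda|\tau|)^d\bigr)\ \text{ for parallel lines}.
\]
In the second case, either pairing of incoming with outgoing outer legs may be used. The constants decay rapidly in the distance between the two cubes on each line, and in the distance from the origin of the cubes on an $a\bar a$ line.
\end{lemma}

\begin{proof}
The product of the two kernels is $\int f(x,p)e^{ip\cdot(x-x')}dp$, where $p$ ranges over a set of bounded diameter and $f$ is a convolution of the two symbols.

For antiparallel lines the phase in this convolution is linear. So $|\partial_x^\alpha f|\lesssim\lambda^{|\alpha|}\jb{(\tau p-z)/\jb\tau^{1/2}}^{-d-1}$, where $z$ comes from the translations. For each $p$ we obtain two multiplication operators, and integration in $p$ gives the claim.

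For parallel lines, completing the square shows that $f$ is $e^{-i\tau|p|^2/4}$ times a linear phase times a symbol in $\jb\tau^{-d/2}\mathsf S_\tau$. The two-particle operator has left symbol $\int e^{iq\cdot(x_1-x_2)}f(x_1,k_1+k_2)\,dq$, with $q$ in a set of bounded diameter. After removal of the free evolution, the multiplier $e^{i\tau|k_1-k_2|^2/4}$ remains. On unit cubes it shifts labels within a bounded distance of a $d$-dimensional ball of radius $O(\lambda|\tau|)$, with rapidly decaying tails. Its norm is therefore $O((1+\lambda|\tau|)^d)$.

The last assertion follows from Lemma \ref{lem:symbol}.
\end{proof}

Consider a sunset or triangle with fixed vertex times, in which two pure lines between the same vertices span a time $\tau$. By Lemmas \ref{lem:graph} and \ref{lem:rung}, its norm, without the factors $\lambda$, is at most $\Lambda\mathfrak d(\tau)$ times the norms of its other lines. Here
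\[
\mathfrak d(\tau)=\min\bigl\{\jb\tau^{-d/2}(1+\lambda|\tau|)^d,\ (1+\lambda|\tau|)^{-d}\bigr\}.
\]
Put $\tau_0=\lambda^{-1/4}$. Splitting the integrals at $\lambda^{-1}$ and $\lambda^{-4/3}$, we find for $d\ge12$
\begin{equation}\label{tails}
\int_{\tau_0}^\infty\mathfrak d\,d\tau\lesssim\lambda^{5/4},\qquad\int_{\tau_0}^\infty\tau\,\mathfrak d\,d\tau\lesssim\lambda .
\end{equation}

\begin{lemma}\label{lem:res}
Inserting a residual between two lines multiplies the product of their norms by at most $\Lambda\lambda^2$.
\end{lemma}

\begin{proof}
The left symbol of $\Sigma_2(t,s)e^{-i\tau\Delta/2}$ is a sum of integrals $\lambda^2\iint e^{i\tau p\cdot q}g_1g_2g_3\,dp\,dq$ with $g_i\in\mathsf S_\tau$. By \eqref{short} and stationary phase,
\[
\Sigma_2(t,s)=\lambda^2\Op(\sigma_2(\tau))U(t,s)+O(\Lambda\lambda^2\jb\tau^{2-d}/T).
\]
The error is a mark of norm $\Lambda\lambda^2$.

In $\Sigma_3$, the region $\tau_{\max}>\tau_0$ contributes $\Lambda\lambda^3T\cdot\lambda$ by \eqref{tails}, and the same holds for the frozen triangle. In the remaining region, replace each line by its leading term \eqref{short}. These symbols vary on the scale $T$ in $t,x$ and on the scale $(\Lambda\tau_0)^{-1}$ in $k$. By the composition formula we may freeze them at the first vertex. The phases containing $V$ then cancel at the middle vertex. At fixed times the error is $\Lambda\tau_0^2/T$, so its total norm is $\Lambda\lambda^3\tau_0^4=\Lambda\lambda^2$. Times within $2\tau_0$ of the ends of $[0,\theta_*T]$ contribute less.

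In view of \eqref{Xi}, it remains to treat
\[
X'(t,s)=\lambda^2\Op(\sigma(t,t-s))U(t,s)-\lambda^2\delta(t-s)\int\Op(\sigma(t,\tau))\,d\tau,
\]
where $\sigma=\sigma_2+\lambda\sigma_3$, with $\sigma_3$ restricted to $\tau_{\max}\le\tau_0$. Let $m(\tau)$ be the supremum plus the total variation in $t$ of $U(t)^*\Op(\sigma(t,\tau))U(t)$ in $\mathcal A$. Its derivative in $t$ gains $\Lambda/T$, so $\int|\tau|m(\tau)\,d\tau\le\Lambda$.

Compose $X'$ on the right with an elementary line ending at time $s'$. The two terms cancel, except for a factor $\one_{I_*}(t-\tau)-\one_{I_*}(t)$, where $I_*=I\cap(s'+I'')$. So $t$ lies within $|\tau|$ of a constant, or of $s'$ plus a constant. Fix this offset and compose on the left with an elementary line. The result is a superposition of elementary lines of mass $O(\lambda^2m(\tau))$. Integration over the offset and $\tau$ completes the proof.
\end{proof}

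\subsection{Soft marks}
Let $B(s)=\int Pf_y(s,\cdot)\mathsf t_yP\,d\nu(y)$, where the functions $f_y$ have spectra in $|q|\le3r$. The insertion $-i(\bar bBa-\bar aBb)$ is called a \emph{soft mark}. Its norm is at most a constant times
\[
|B|:=T\sup_s\int(1+r|y|)\,[f_y(s)]\,d|\nu|(y).
\]

\begin{lemma}\label{lem:ward}
Suppose that all legs belong to one copy.

\emph{(a)} In $G(t,s)B(s)G(s,t')$, the sum over species vanishes if $s>t,t'$. If $s<t,t'$, it replaces $B$ by the $\bar bb$ mark $-i[B(s),C(s)]$, whose norm is $O(r|B|)$.

\emph{(b)} The kernel of $\delta G(t,t')=\int PG(t,s)B(s)G(s,t')P\,ds$ satisfies
\[
|\delta G(t,x;t',x')|\le\Lambda\lambda^2\bigl(\lambda^{-3/5}+|t-t'|+|x-x'|\bigr)|B| .
\]
\end{lemma}

\begin{proof}
(a) The identities are matrix multiplication. Write $C$ as an integral of operators $e^{i\xi\cdot x/T}\mathsf t_z$ against a Schwartz function. Commuting $f$ with $\mathsf t_z$ gains $r|z|$. Commuting $\mathsf t_y$ with the exponential gains $|y||\xi|/T\le r^2|y||\xi|$.

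(b) Take $B=Pf\mathsf t_yP$ with $|f|\le1$. Times $s$ between $t$ and $t'$ contribute $\Lambda|t-t'|$. For $s<t,t'$, put $\tau=t-s$ and
\[
I(s)=\langle P\delta_x,R(t,s)[B,C]R^\dagger(t',s)P\delta_{x'}\rangle .
\]
Clearly $|I|\le\Lambda$. Since $T\lambda r=\lambda^{-3/5}$, it suffices to prove
\begin{equation}\label{Is}
|I(s)|\le\Lambda\Bigl(\lambda r+\frac{1+|y|+|t-t'|+|x-x'|}\tau\Bigr).
\end{equation}

Let $E_j$ have kernel $(z-z')_jC(z,z')\int_0^1f(z'+a(z-z'))\,da$, and put $F_j=PE_j\mathsf t_yP$. By Schur's test, in operator norm,
\[
[B,C]=\sum_j[\partial_j,F_j]+O\Bigl(\frac{1+|y|}T\Bigr),\qquad
\|F_j\|\lesssim1,\quad\|[\mathsf x,F_j]\|\lesssim1+|y|,\quad\|[D,F_j]\|\lesssim r,
\]
where $\mathsf x$ is the position operator.

Let $\mathsf X(t)=U(t,s)^*\mathsf xU(t,s)=\mathsf x+\tau D+\mathsf Z(t)$, so that $\mathsf Z''=-\nabla V(\mathsf X)$. A Fourier expansion of $V$ gives $\|[\nabla V(\mathsf X),F]\|\lesssim\lambda T^{-2}\|[\mathsf X,F]\|$. Hence $\|[\mathsf Z,F_j]\|\lesssim\lambda(1+|y|+\tau r)$, and
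\[
[D,F_j]=\tau^{-1}[\mathsf X(t),F_j]+O\bigl(\lambda r+(1+|y|)/\tau\bigr).
\]

The operators $Y=\mathsf xR-R\mathsf X$ and $Y_1=DR-R\mathsf X'$ vanish at $t=s$ and satisfy
\[
\partial_tY=\mathcal HY+Y_1+O(T^{-1}),\qquad\partial_tY_1=\mathcal HY_1+O\bigl(T^{-2}(1+\lambda\|Y\|)\bigr).
\]
So $\|Y\|\lesssim1$, and the same argument applies to $(R^\dagger)^*$. In the commutator with $\mathsf X(t)$ we may therefore replace $\mathsf X(t)$ on the left by $x$, with error $\Lambda$. On the right we may replace it by $\mathsf X(t')$ and then by $x'$, with error $\Lambda\jb{t-t'}$, because $\mathsf X'=D+O(\lambda)$. This proves \eqref{Is}.
\end{proof}

\section{Estimates of diagrams}\label{sec:est}

In this section we prove Proposition \ref{prop:main}.

\subsection{Links and components}
Join the external legs at $x_i$ and $x_i'$ by a rank one \emph{root mark}, of norm $\Lambda$. At every quartic vertex insert
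\[
1=h+\chi(p/r)\bigl(1-\tfrac12\chi(q/r)\bigr)+\chi(q/r)\bigl(1-\tfrac12\chi(p/r)\bigr).
\]
In the last two terms, split the vertex into the two pairs of legs which exchange the small momentum, and call it a \emph{link}. The pair containing the output is its \emph{receiving end}, and the other is its \emph{emitting end}. The two possible directions count as different diagrams.

After the splitting, the diagram falls into \emph{components}. Each is a graph with hard vertices, or a closed line without vertices. Its edges carry link ends, residuals, root marks and possibly the source. We call such edges \emph{marked}.

In each component with a root mark, open the edge at one such mark. In every other component choose an emitting end, and open the edge there, so that following the chosen links always leads to a component with a root mark. This is possible unless the amplitude vanishes: take the latest emitting ends in one nonzero term. The choice is then kept for all species and times. We call the chosen links \emph{tree links} and the others \emph{cut links}.

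For a cut link, fix the time and the exchanged momentum, and expand the remaining multiplier in translations. This leaves two marks of norm $O(1)$, at the cost
\begin{equation}\label{cut}
\lambda Tr^d\le\lambda^{19/5}.
\end{equation}
The tree links are evaluated from the leaves upward. A component with operator $\mathcal K(t)$ emits a soft mark $B$ into its parent, and \eqref{diag} gives
\begin{equation}\label{emit}
|B|\le\Lambda\lambda^{-1}\sup_t\|\mathcal K(t)\|_{\mathcal A}.
\end{equation}

\subsection{Ladders}
A \emph{ladder} is a maximal chain of adjacent rungs in a component whose rungs and rails are unmarked. We cannot afford a factor $\Lambda$ for each of its rungs.

Split every interior rung with parallel lines according to whether its time difference exceeds $\lambda^{-3/2}$, and call it \emph{far} if so. Retain the first rung, the last rung and the far rungs. Pure lines change labels by at most $\Lambda$, up to negligible tails. The two packets in a far rung meet at both ends, so their momenta differ by at most $\Lambda\lambda^{1/2}$. By Proposition \ref{prop:count}(a), each far rung gains $\lambda^2$.

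\begin{lemma}\label{lem:ladder}
A segment of $l$ rungs between two successive retained rungs is a joint mark on two rails, of norm at most $\Lambda C^l/\lfloor l/2\rfloor!$, with $C$ independent of $\lambda$.
\end{lemma}

\begin{proof}
Fix species, copies and times, and decompose all legs into unit frequency cubes. In Lemma \ref{lem:rung} use the pairing that runs along the ladder. For $|\tau|\le\lambda^{-3/2}$ we have $1+\lambda|\tau|\lesssim\jb\tau^{1/3}$. Each rung thus contributes $C\lambda^2\jb\tau^{-d/6}\le C\lambda^2\jb\tau^{-2}$, and each rail contributes $C$.

The cubes on $a\bar a$ lines, and the differences of cubes along the other lines, have summable weights. The four outer cubes can be chosen in $\Lambda$ ways. Given these data, conservation of momentum determines each output cube up to $O(1)$ choices, in increasing order of time. So the sum over cubes costs $\Lambda C^l$.

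Following outputs from the middle rung, one must leave the segment. This gives increasing times on at least $\lfloor l/2\rfloor$ distinct rungs. The time integral is therefore at most $(C\lambda^2T)^l/\lfloor l/2\rfloor!$.
\end{proof}

Replacing each segment by its two rails gives the \emph{reduced diagram}. There are at most $C^l$ segments of length $l$, so summing over them costs $\Lambda$ per segment.

A two-point set with a shortened rail inside it contains both adjacent rungs. Indeed, if it contains the rail $vv'$ but not the partner $w$ of $v$, its boundary contains the double edge $vw$ and an edge of the path $v'w'w$. Hence every loop, sunset or triangle of the reduced diagram has a marked edge.

Likewise, every chain of three rungs has a marked edge or a far rung. So in each component, $\varpi$ is at most three times the number of marked edges and far rungs.

\subsection{Clean components}
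A component is \emph{clean} if it has no root mark, no source and no end of a cut link. All its outputs lead to its only emitting end, so it involves a single copy. Define
\[
g(0)=\tfrac53,\qquad g(1)=\tfrac{23}{20},\qquad g(i)=\tfrac25\quad(i\ge2).
\]

\begin{lemma}\label{lem:clean}
Let a reduced clean component have $n$ vertices and $j$ residuals or far rungs, and let it receive soft marks $B_1,\dots,B_i$. The mark $B$ that it emits satisfies
\[
|B|\le\Lambda^{n+i+j}\,\lambda^{g(i)-1+j/3}\prod_l|B_l| .
\]
\end{lemma}

\begin{proof}
Lemmas \ref{lem:graph} and \ref{lem:res}, Proposition \ref{prop:count}(a) and \eqref{emit} give the exponent $2j-1$. This suffices if $j\ge1$. Let $j=0$. We must gain a factor $\lambda^{g(i)}$ over that bound.

If $n=0$, then $i\ge1$, because pure loops are absent. Lemma \ref{lem:ward}(b) gains $\lambda^{7/5}$ when $i=1$. Here and below, bounds on the supremum give bounds on $[\,\cdot\,]$. The reason is that we may treat each piece of the incoming mark separately, and pure lines move frequencies by at most $\Lambda\lambda$, up to negligible tails. When $i\ge2$, Lemma \ref{lem:ward}(a) at the earliest mark gains $r$.

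If $n\ge1$, choose a minimal two-point set $S$. When $|S|\ge4$, we gain $\lambda^{5/3}$ by \eqref{factor} and Proposition \ref{prop:count}(b). Otherwise $S$ contains a soft mark. Split the time integral according to the earliest among the vertices and marks of $S$. This splitting does not depend on the species.

\emph{The earliest is a mark.} Lemma \ref{lem:ward}(a) gains $r$. For a triangle, Proposition \ref{prop:count}(c) gains $\lambda$ in addition.

\emph{The earliest is a vertex.} The latest is a vertex too, by Lemma \ref{lem:ward}(a), so $S$ is not a loop. Fix the time $s$ of one mark. If all vertex times of $S$ are within $\lambda^{1/2}T$ of $s$, Proposition \ref{prop:count}(c) gains $\lambda^{1/2}$ for a sunset and $\lambda^{3/2}$ for a triangle. Otherwise a multiple edge spans a time at least $\lambda^{1/2}T/2$. The fixed time bound of Lemma \ref{lem:graph} then turns $S$ into a mark with gain $(\lambda T)^3\lambda^{d/2}\le\lambda^3$.

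This settles $i\ge2$, and also $i=1$ for a triangle. Two cases with $i=1$ remain.

\emph{A sunset with one mark.} Its lines are $\delta G$ and two pure lines. By \eqref{tails}, the region $|\tau|>\tau_0$ is a mark of norm $\Lambda\lambda^{5/4}|B_1|$.

Let $|\tau|\le\tau_0$. The kernel of a pure line has $L^2$ norm at most $\Lambda$ in either variable, and is concentrated in $|x-x'|\le\Lambda\jb\tau$. By Lemma \ref{lem:ward}(b) and Schur's test, the sunset has operator norm at most $\Lambda\lambda^2\lambda^{7/5}|B_1|$. Translations of size $1/r\le\lambda^{-3/5}$ do not affect this. For each frequency piece of $B_1$, the sunset moves positions by less than $\lambda^{-1}$, and frequencies by a fixed vector plus $O(\Lambda\lambda)$, up to negligible tails. So the same bound holds in $\mathcal A$. Integration over both times gives the gain $\lambda^{7/5}\tau_0=\lambda^{23/20}$.

\emph{A loop with one mark.} By Lemma \ref{lem:ward}(b), the vertex and its loop act on the remaining line as a soft mark of size $\Lambda\lambda^{2/5}|B_1|$, plus a negligible mark. We conclude by induction on $n$. Each step enlarges the spectrum by $\Lambda\lambda$, so it stays within $|q|\le3r$.
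\end{proof}

\subsection{Summation}
Let a reduced diagram have $n$ hard vertices, and let $j$ count its links, residuals and far rungs. Put $m=n+j+J$. Let $\mathcal G$ be the sum of the absolute amplitudes of the diagrams that reduce to it. Assume first that there is no source.

For every $i\ge0$,
\[
g(i)-1\ \ge\ \tfrac1{40}+\tfrac58(1-i).
\]
If a component without root mark is not clean, \eqref{emit} gives the exponent $-1$, which falls short of the right side by less than $\frac53$. A cut link affects at most two components, and $\frac{19}5-\frac{10}3>\frac1{40}$ in \eqref{cut}. The tree links form a forest, so the sum of $1-i$ over the components without root marks is nonnegative. Therefore
\begin{equation}\label{first}
\mathcal G\le\Lambda^m\lambda^{j/40}.
\end{equation}
Using instead Lemma \ref{lem:rigid}(a) and Proposition \ref{prop:count}(a) in every component gives
\begin{equation}\label{second}
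\mathcal G\le\Lambda^m\lambda^{n/215-C(j+J)}.
\end{equation}

We also need a gain when $j=0$ and $n\ge1$. A component with vertices and no triple edge has $Z\ge1$, and gains $\lambda^{1/5}$. Otherwise some sunset has a root mark on an edge $e$. That mark is negligible unless its packets pass through the external points at the external time $\theta_0T$. So, once the shifts are fixed, the position of $e$ at time $\theta_0$ is prescribed up to $\Lambda$. In the type $2$ step of the sunset, with time variable $\theta$, the momentum of $e$ is then confined to a ball of radius $\Lambda\lambda/|\theta-\theta_0|$. This event has $\mu$-measure at most $\Lambda\lambda$, and the Cauchy--Schwarz inequality gains $\lambda^{1/2}$.

Every nontrivial diagram thus satisfies $\mathcal G\le\Lambda^m\lambda^{1/40}$. By \eqref{first} and \eqref{second}, $\mathcal G\le\Lambda^m\lambda^{cm}$ for some $c>0$ once $m$ exceeds a constant depending on $J$. The number of reduced diagrams with given $m\lesssim\log T$ is at most $(Cm)^{Cm}\le\Lambda^m$. Summing over $m$ gives the error $O(\lambda^{1/50})$.

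A source adds one marked edge and spoils at most one clean component, at the cost $\lambda^{-5/3}$ in \eqref{first}. This proves Proposition \ref{prop:main}. \qed

\section{Effective dynamics}\label{sec:dyn}

Let $N=\lceil A_0\log T\rceil$. In this section, exponents denoted by $C$ do not depend on $A_0$, which is chosen last.

\subsection{The approximate solution}
Let $\sum u^{(n)}\zeta^n$ solve \eqref{zeta} \emph{without} truncation, with datum $\Pi_0u_{\rm in}$. Let $\sum w^{(n)}\zeta^n$ solve its linearization with datum $P_K\delta_y$ or $iP_K\delta_y$ at time $s$. Here $M_0\le K=T^{o(1)}$ and $|y|\le2T^4$. Put $M_1=M_0\log^4T$ and $M=K\log^4T$.

\begin{lemma}\label{lem:loc}
Let $n\le N$. Up to errors $O(e^{-\log^3T})$ in every moment of every Sobolev norm, $u^{(n)}$ and $w^{(n)}$ agree with their truncated versions. Up to the same errors, $u^{(n)}$ lives in $|k|\le M_1$, $|x|\le T^3$, and $w^{(n)}$ lives in $|k|\le M$, $|x|\le T^5$.
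\end{lemma}

\begin{proof}
The spectra of $V$ and $\rho$ lie in $|q|\le4M_0$, and $\int|q||\hat V|\,dq\lesssim\lambda/T$. So $U$ is uniformly bounded on the algebras $e^{-\jb D/K}H^\sigma$, $\sigma>d/2$. Duhamel's formula bounds the $n$th coefficients in these spaces by $T^{C(n+1)}$, in any fixed moment. Frequencies above $K\log^4T$ therefore contribute $T^{CN}e^{-\log^4T}$. For $u^{(n)}$ we may take $K=M_0$.

With the same error we may also replace $\Delta$ by $P\Delta$. Since $\chi$ is Gevrey, $P$ is then bounded for the weight $\exp(\jb{x/T^2}^{1/2})$, and conjugation by this weight changes $P\Delta$ by $O(\Lambda/T^2)$. The same crude induction gives the spatial localization of $u^{(n)}$. For $w^{(n)}$, replace $T^2$ by $T^4$.
\end{proof}

The sums in Proposition \ref{prop:main} are analytic in the $\zeta_j$. For $A$ large, their coefficients of degree at most $2JN$ are the moments of the truncated $u^{(n)}$. With a source and $J=1$, they are the second moments of the response to $\mathfrak gP_K\delta_y$, where $\mathfrak g$ is an independent complex Gaussian. Cauchy's inequalities and Lemma \ref{lem:loc} give
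\begin{equation}\label{cauchy}
\E|u^{(n)}(t,x)|^{2J}\lesssim\varrho^{-2Jn},\qquad\E|w^{(n)}(t,x)|^2\lesssim T\varrho^{-2n}\qquad(n\le N).
\end{equation}

Put $v=\sum_{n\le N}u^{(n)}$. Its moments differ from the sums of Proposition \ref{prop:main} at $\zeta_j=1$ by $O(\varrho^{-N})$. At that point $W^0_{jl}=W$, so $C_{jl}(\theta T)=F_\theta+O(\lambda)$. Hence, for $A_0$ large,
\begin{equation}\label{vmom}
v\text{ satisfies \eqref{moments}, without the factor }\one_{\mathcal E}.
\end{equation}

Lemma \ref{lem:loc} converts \eqref{cauchy} into bounds $T^C\varrho^{-n}$ in Sobolev norms, and the equations control time derivatives. By Chebyshev's inequality, outside an event of probability $o(T^{-b})$ we have $\sup_t\|u^{(n)}\|_{H^{s_0+2}}\le T^C\varrho^{-n}$ for all $n\le N$. The Taylor coefficients of $c$ and $\rho$ are $O(\varrho^{-n})$, and only terms of total degree above $N$ fail to cancel in the equation for $v$. Hence
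\begin{equation}\label{defect}
\sup_t\bigl\|i\partial_tv+\tfrac12\Delta v-\lambda|v|^2v\bigr\|_{H^{s_0}}\le T^C\varrho^{-N}.
\end{equation}

All moments of $v(t,x)$ are bounded. A union bound on a grid with polynomially many points, and a diagonal argument, give $\|v\|_{L^\infty_{t,x}}\le M_2$ outside another such event, for a deterministic $M_2=T^{o(1)}$. The function $v$ does not depend on $K$, so we may now fix
\[
K=100(M_1+M_2^2).
\]

\subsection{Stability}
Let $\Phi(t,s)$ be the real-linear propagator of
\begin{equation}\label{lin}
i\partial_tw+\tfrac12\Delta w=\lambda(2|v|^2w+v^2\bar w).
\end{equation}

\begin{lemma}\label{lem:stab}
For $A_0$ large, outside an event of probability $o(T^{-b})$, we have $\|\Phi(t,s)\|_{H^{s_0}\to H^{s_0}}\le T^C$ for all $s\le t$.
\end{lemma}

\begin{proof}
Let $\Pi=\chi(x/T^4)P_K$ and $\mathcal N=\sup_{s\le t}\|\Phi(t,s)\|_{L^2\to L^2}$, which is finite.

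\emph{Low frequencies.} The function $\sum_{n\le N}w^{(n)}$ solves \eqref{lin} up to terms of degree above $N$. Write $\Pi^*f=\int\chi(y/T^4)f(y)P_K\delta_y\,dy$. Apply \eqref{cauchy}, integrate in $y$ and $s$, and use Chebyshev's inequality and Duhamel's formula. Outside an exceptional event,
\begin{equation}\label{low}
\int_0^{\theta_*T}\sup_{t\ge s}\|\Phi(t,s)\Pi^*\|\,ds\le T^C(1+\varrho^{-N}\mathcal N).
\end{equation}

\emph{High frequencies.} A solution of \eqref{lin} satisfies $\frac d{dt}\|w\|_2^2=2\lambda\operatorname{Im}\int v^2\bar w^2$. Replace $v$ by $P_{M_1}v$, and split one factor $w$ into $P_Kw$ and $(1-P_K)w$. By Lemma \ref{lem:loc}, the first part is at most $T^C\|\Pi w\|_2\|w\|_2$, up to a negligible multiple of $\|w\|_2^2$.

In the second part, let $k_1,k_3$ be the frequencies of $v$, and $k_2,k_4$ those of $w$, with $|k_2|\ge K$. Then $\Omega=|k_2|^2+|k_4|^2-|k_1|^2-|k_3|^2\gtrsim K^2$. Expand $1/\Omega$ in a Fourier series in $(k_1,k_3)$ on a box of size comparable to $M_1$. The coefficients are $O(K^{-2})$ and summable, uniformly in $k_2$. The quadrilinear form with this multiplier is therefore $O(K^{-2})$ on $L^\infty\times L^\infty\times L^2\times L^2$.

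Adding a suitable multiple of this form to $\|w\|_2^2$ cancels the second part. The correction is $O(\lambda)\|w\|_2^2$. By \eqref{defect} and \eqref{lin}, the new terms in the derivative are at most $C(\lambda^2K^{-2}M_2^4+T^C\varrho^{-N})\|w\|_2^2\lesssim T^{-1}\|w\|_2^2$. Gr\"onwall's inequality, backward in time, gives
\[
\|w(s)\|_2\lesssim\|w(t)\|_2+T^C\int_s^t\|\Pi w(s')\|_2\,ds' .
\]

\emph{Duality.} The flow preserves $\operatorname{Im}\langle w,w'\rangle$, so its real adjoint is $\Phi(t,s)^*=-i\Phi(s,t)i$. Thus $\|\Phi(s,t)\|=\|\Phi(t,s)\|$ and $\|\Pi\Phi(s',t)\|=\|\Phi(t,s')\Pi^*\|$. Together with \eqref{low}, this yields $\mathcal N\le T^C(1+\varrho^{-N}\mathcal N)$. For $A_0$ large, $\mathcal N\le2T^C$.

Finally, differentiating \eqref{lin} in $x$ gives the same equation with forcing terms that contain fewer derivatives of $w$. Induction gives the bound in $H^{s_0}$.
\end{proof}

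\subsection{Proof of Theorem \ref{main}}
Let $\mathcal E$ be the event on which the preceding bounds hold and $\|u_{\rm in}-\Pi_0u_{\rm in}\|_{H^{s_0}}\le\varrho^{-N}$. The last norm is negligible in mean square, so $\mathcal E$ has probability at least $1-T^{-b}$.

On $\mathcal E$, let $e(t)=\sup_{t'\le t}\|u(t')-v(t')\|_{H^{s_0}}$. As long as $u$ exists, \eqref{defect}, Lemma \ref{lem:stab} and the algebra property of $H^{s_0}$ give
\[
e\le T^C(\varrho^{-N}+e^2+e^3).
\]
Choose $A_0$ large. By continuity $e\le T^{-1}$, and the local theory in $H^{s_0}$ extends $u$ to $[0,\theta_*T]$.

Now \eqref{moments} follows from \eqref{vmom}, because $\|u-v\|_\infty\lesssim T^{-1}$ on $\mathcal E$, and the complement of $\mathcal E$ contributes $O(T^{-b/2})$ to each moment of $v$. To obtain \eqref{wigner}, expand the square and use \eqref{moments} with $J=1,2$. The direct terms cancel. The exchange term is $O(T^{-d})$, since $F_\theta(x,x')$ decays rapidly in $x-x'$. \qed

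\end{document}
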